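\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\SO}{\operatorname{SO}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Dist}{\operatorname{Dist}}
\newcommand{\one}{\mathbf 1}
\newcommand{\bA}{\mathbf A}
\newcommand{\T}{\mathcal T}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}

\begin{document}

\title{The Riesz-Sobolev inequality on rotation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an exact rearrangement inequality for convolution on $\SO(n)$. For large $n$, among triples of sets of prescribed measures, not extremely close to $0$ or $1$, the quantity $\langle\one_A*\one_B,\one_C\rangle$ is maximized precisely by compatible preimages of spherical caps. Near equality forces proximity to such a triple, with the optimal exponent. A corresponding result holds on $\SO(3)$ for convolutions of many sets. We also bound the Fourier coefficients of a set of arbitrary measure in any compact connected Lie group. This bound is attained on every $\SO(n)$.
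\end{abstract}
\maketitle

\section{Introduction}

According to Riesz \cite{riesz} and Sobolev \cite{sobolev}, subsets of $\mathbb R^d$ of finite measure satisfy
\begin{equation}\label{RS}
\langle \one_A*\one_B,\one_C\rangle\le \langle \one_{A^\star}*\one_{B^\star},\one_{C^\star}\rangle ,
\end{equation}
where $E^\star$ is the centered ball with the same measure as $E$. Burchard \cite{burchard} found the cases of equality. Christ showed that near equality forces the sets to be close to an extremizing triple, with the optimal exponent, first on the line \cite{christ1} and then in all dimensions \cite{christ2}. On the circle, \eqref{RS} holds with arcs in place of balls \cite{FL,baernstein}. Christ and Iliopoulou \cite{CI} extended the inequality and its stability to compact connected Abelian groups. These proofs use commutativity, either to slide intervals along lines or to invoke additive inverse theorems.

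It is natural to ask what replaces \eqref{RS} in a simple compact Lie group. Burchard \cite[\S1]{problems} has pointed out that on the orthogonal group, rearrangement about the identity gives a false inequality. The classical inequality on spheres \cite{BT}, sharpened in \cite{oneill}, requires one of the three functions to be a decreasing radial kernel from the outset.

Two other lines of work bear on the question. The first concerns small sets. Jing, Tran and Zhang \cite{JTZ} for $\SO(3)$, and Machado \cite{machado} in general, proved that neighborhoods of large subgroups minimize the measure of product sets, asymptotically as the measures tend to zero. The second concerns large sets. Gowers \cite{gowers} showed that in a group with no nontrivial representations of small dimension, the left side of \eqref{RS} is close to the product of the three measures. Ellis, Kindler, Lifshitz and Minzer \cite{EKLM} proved such estimates on $\SO(n)$ for measures as small as $\exp(-cn^{1/3})$. These results are approximate, and identify neither the maximum nor the maximizers. In alternating groups, an exact theorem for the different problem of product-free sets is due to Keevash, Lifshitz and Minzer \cite{KLM}.

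In this paper we determine the maximum on $\SO(n)$ for large $n$ and for all measures between $\exp(-n^{1/50})$ and $1-\exp(-n^{1/50})$. We classify the maximizers, and we prove the analogue of the near equality theorem of \cite{christ1}. We know of no earlier exact inequality of the form \eqref{RS}, for arbitrary sets, in a simple compact group.

The restrictions on $n$ and on the measures may well be unnecessary, but we have not removed them. In particular we do not prove the inequality for three sets in $\SO(3)$. That case would imply the conjecture, stated in \cite{JTZ}, that $\mu(A^2)\ge4\mu(A)(1-\mu(A))$ for open sets with $\mu(A)\le\frac12$. For $\SO(3)$ we prove the inequality for many sets, and also a sharp inequality for one set and two $L^2$ functions, which holds for all measures.

\section{Main Theorems}

Let $\mu$ be Haar probability measure, and let $e$ be the identity element. For $k\ge3$ put
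\[
\T(f_1,\dots,f_k)=(f_1*\cdots*f_k)(e).
\]
For a tuple of measurable sets $\bA=(A_1,\dots,A_k)$ write $\T(\bA)=\T(\one_{A_1},\dots,\one_{A_k})$. Thus $\T(A,B,C^{-1})=\langle\one_A*\one_B,\one_C\rangle$. Set
\[
a_j=\mu(A_j),\qquad \bar a_j=\min(a_j,1-a_j).
\]

The rearrangement of $A_j\subset\SO(n)$ is the \emph{cap}
\[
A_j^\star=\{g: g_{11}>\tau_j\},\qquad \mu(A_j^\star)=a_j .
\]
It is a neighborhood of the subgroup $\SO(n-1)$, and it is invariant under inversion.

Indices are taken modulo $k$. The form $\T$ is invariant under cyclic permutations, and under the symmetries $A_j\mapsto u_j^{-1}A_ju_{j+1}$ with $u_j\in\SO(n)$. The orbit of $\bA^\star$ under these symmetries consists of the tuples
\[
A_j^{v}=\{g:\langle v_j,gv_{j+1}\rangle>\tau_j\},\qquad v_1,\dots,v_k\in S^{n-1}.
\]
Define
\[
\Dist(\bA)=\min_v\max_j\ \mu(A_j\bigtriangleup A_j^v)/\bar a_j .
\]
This quantity never exceeds $2$.

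\begin{theorem}\label{main}
There are absolute constants $n_0$ and $c>0$ with the following property. Let $n\ge n_0$ and $2\le L\le n^{1/50}$. Let $A_1,A_2,A_3\subset\SO(n)$ be measurable sets with $e^{-L}\le a_j\le1-e^{-L}$. Then
\begin{equation}\label{mainineq}
\T(\bA)\le\T(\bA^\star)-c\,L^{-8}n^{-1/2}\,\bar a_1\bar a_2\bar a_3\,\Dist(\bA)^2 .
\end{equation}
In particular $\T(\bA)\le\T(\bA^\star)$. Equality holds if and only if $\bA=\bA^v$ for some $v$, up to null sets.
\end{theorem}

The exponent $2$ cannot be lowered. Indeed, multiply $A_1^\star$ on the left by a rotation that moves $e_1$ through a small angle $\vartheta$, and leave the other two caps alone. Then $\Dist\asymp\vartheta$, while $\T$ decreases by $O(\vartheta^2)$. For fixed measures the factor $n^{-1/2}$ is also optimal, since $\T(\bA)-a_1a_2a_3=O(n^{-1/2})$ for every triple.

Applying the theorem to the complement of $A_1$ gives the sharp lower bound
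\[
\T(\bA)\ge\T\big(\{g_{11}<-\tau_1\},A_2^\star,A_3^\star\big).
\]

Let $\Psi_m(a)$ be the integral of the coordinate $x_1$ over the cap $\{x_1>\tau\}\subset S^m$ of measure $a$, with respect to normalized surface measure. For instance $\Psi_1(a)=\pi^{-1}\sin\pi a$ and $\Psi_2(a)=a(1-a)$. Write $\widehat f(\pi)=\int f\,\pi\,d\mu$.

\begin{theorem}\label{fourier}
Let $G$ be a nontrivial compact connected Lie group, and let $m$ be the least codimension of a proper closed subgroup. For every measurable $E\subset G$ and every nontrivial irreducible unitary representation $\pi$,
\[
\|\widehat{\one_E}(\pi)\|_\op\le\Psi_m(\mu(E)).
\]
Consequently, if $f,g\in L^2(G)$ and $\int f=0$, then
\[
|\langle f*g,\one_E\rangle|\le\Psi_m(\mu(E))\,\|f\|_2\|g\|_2 .
\]
\end{theorem}

For $\SO(n)$ with $n\ne4$ one has $m=n-1$ \cite{MS}, and caps attain the bound for every value of $\mu(E)$. For $\SO(4)$ one has $m=2$, and the bound is attained by preimages of caps in the quotient $\SO(3)$. In particular, among Cayley graphs of density $a$ on $\SO(3)$, the smallest normalized spectral gap is exactly $a$.

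\begin{theorem}\label{many}
Let $n\ge3$, $n\ne4$, and $\eps>0$. There exist $k_0$ and $c>0$, depending only on $n$ and $\eps$, with the following property. If $k\ge k_0$ and $A_1,\dots,A_k\subset\SO(n)$ have measures in $[\eps,1-\eps]$, then
\[
\T(\bA)\le\T(\bA^\star)-c\,\Dist(\bA)^2\prod_{j=1}^k\Psi_{n-1}(a_j).
\]
\end{theorem}

\section{Outline and notations}

Symmetrization is unavailable, and representation theory takes its place. The proof of Theorem~\ref{main} has the following steps.

\begin{enumerate}
\item The defining representation dominates $\T(\bA)-a_1a_2a_3$. We estimate its contribution in \S\ref{linear} and that of the others in \S\ref{higher}.
\item For a nearly extremal triple, the product of the three Fourier coefficients has an eigenvalue close to the largest possible value. The corresponding eigenvector selects a nearby triple of caps (\S\ref{align}).
\item We expand $\T$ about these caps. The first order terms are negative, and are at least quadratic in the distance (\S\ref{expansion}). One second order term is potentially as large as they are. It vanishes identically because of the choice of an eigenvector in the preceding step.
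\item The remaining terms are bounded by Fourier analysis unless the perturbation is extremely small (\S\ref{moderate}). In that case they are reduced to the boundaries of the caps (\S\ref{tiny}).
\end{enumerate}
The expansion about an extremizer and the reduction to its boundary follow the scheme of \cite{christ2}. Theorem~\ref{fourier} is proved by an independent monotonicity argument in \S\ref{coeff}. It is applied to Theorem~\ref{many} in \S\ref{manysec}.

By the Peter-Weyl theorem,
\begin{equation}\label{PW}
\T(f_1,\dots,f_k)=\sum_\pi d_\pi\tr\big(\widehat f_1(\pi)\cdots\widehat f_k(\pi)\big),\qquad
\|f\|_2^2=\sum_\pi d_\pi\|\widehat f(\pi)\|_\HS^2 .
\end{equation}
We call $\pi$ a \emph{higher} representation if it is neither the trivial nor the defining representation of $\SO(n)$. Write $\T=\T_0+\T_1+\T_2$ for the contributions of the trivial, the defining, and the higher representations. For $k=3$,
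\begin{equation}\label{T1}
\T_1(f_1,f_2,f_3)=n^{-1/2}\tr\big(N(f_1)N(f_2)N(f_3)\big),\qquad N(f)=\sqrt n\int f(g)\,g\,d\mu(g).
\end{equation}

Give $\SO(n)$ the bi-invariant metric for which the matrices $E_{ij}-E_{ji}$, $i<j$, are orthonormal. Its Ricci curvature is $(n-2)/2$. We use two consequences of the Bakry-\'Emery criterion \cite[Chapter 5]{BGL}. First, a function $F$ with Lipschitz constant $\Lambda$ satisfies
\begin{equation}\label{conc}
\mu\big(|F-\textstyle\int F|>u\big)\le2\exp\big(-(n-2)u^2/4\Lambda^2\big).
\end{equation}
Second, if $F$ is a sum of eigenfunctions of $-\Delta$ with eigenvalues at most $\lambda$, then by hypercontractivity
\begin{equation}\label{hyper}
\|F\|_p\le(p-1)^{\lambda/(n-2)}\|F\|_2\qquad(p\ge2).
\end{equation}

In \S\ref{linear}--\S\ref{tiny}, $c$ and $C$ denote positive absolute constants, and $n$ is large.

\section{Linear functions}\label{linear}

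For a real function $X$ on $\SO(n)$ let
\[
S_a(X)=\sup_{\mu(E)=a}\int_EX=\inf_t\big(at+\E(X-t)_+\big).
\]
Let $Z$ be a standard Gaussian variable, and let $I(a)$ be the corresponding quantity for $Z$. It is the Gaussian isoperimetric profile, and $I(a)\asymp\bar a\sqrt{\log(1/\bar a)}$. The next lemma uses Stein's method, which was applied to these random variables by Meckes \cite{meckes}.

\begin{lemma}\label{stein}
Let $\Theta$ be a real matrix with $\|\Theta\|_\HS=1$, and let $X(g)=\sqrt n\tr(\Theta^Tg)$.
\begin{enumerate}
\item[(a)] If $\bar a\ge\exp(-n^{1/4})$ then $|S_a(X)-I(a)|\le Cn^{-1/4}I(a)$.
\item[(b)] If $|f|\le1$ and $\|f\|_1\le\delta\le1$ then $\int|fX|\le C\delta\sqrt{\log(e/\delta)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $Y=\Theta^Tg$. Then $\Delta X=-(n-1)X$ and $|\nabla X|^2=n(1-\tr Y^2)$. Integration by parts gives
\[
\E[X\psi(X)]=\E[\kappa\,\psi'(X)],\qquad \kappa=\tfrac n{n-1}(1-\tr Y^2)\in[0,3].
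\]
Let $\varphi(x)=(x-t)_+$ and $\sigma\ge\frac12$. Let $W_s=sX+\sqrt{1-s^2}\,\sigma Z$, with $Z$ independent of $g$. For $0<s<1$,
\[
\tfrac d{ds}\E\varphi(W_s)=s\,\E\big[(\kappa-\sigma^2)\varphi''(W_s)\big].
\]
The average of $\varphi''(W_s)$ over $Z$ is a Gaussian density, and lies between $0$ and $(1-s^2)^{-1/2}$. Integrating in $s$, we obtain
\begin{equation}\label{cx}
-\E(\sigma^2-\kappa)_+\le\E(X-t)_+-\E(\sigma Z-t)_+\le\E(\kappa-\sigma^2)_+ .
\end{equation}

The function $\tr Y^2$ has mean $1/n$ and Lipschitz constant at most $2\sqrt2$. By \eqref{conc}, $\sqrt\kappa$ lies between $1-n^{-1/4}$ and $1+n^{-1/4}$ outside a set of measure $Ce^{-c\sqrt n}$. Apply \eqref{cx} with these two values of $\sigma$, add $at$, and minimize over $t$. This gives $|S_a(X)-I(a)|\le n^{-1/4}I(a)+Ce^{-c\sqrt n}$, which implies (a).

For (b), apply \eqref{cx} to $\pm X$ with $\sigma^2=3$. We get $\int|fX|\le\delta t+2\E(\sqrt3Z-t)_+$ for $t\ge0$. Take $t=C\sqrt{\log(e/\delta)}$.
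\end{proof}

From here through \S\ref{tiny} we assume the hypotheses of Theorem~\ref{main}. Put
\[
z=\sqrt n\,g_{11},\qquad t_j=\sqrt n\,\tau_j,\qquad m_j=\int_{A_j^\star}z,\qquad M=m_1m_2m_3,\qquad h=L^{-1/2}.
\]
By invariance under $\SO(n-1)$ on both sides, $N(\one_{A_j^\star})=m_jE_{11}$. Since $\|N(f)\|_\HS=\sup_\Theta\int fX$, part (a) gives
\begin{equation}\label{HSbound}
\|N(\one_{A_j})\|_\HS\le(1+Cn^{-1/4})m_j,\qquad c\,\bar a_j\le m_j\le C\sqrt L\,\bar a_j .
\end{equation}

The variable $z$ has density $\gamma(z)=c_n(1-z^2/n)^{(n-3)/2}$, where $c_n\asymp1$. Direct integration gives $m_j=\frac{n-t_j^2}{n-1}\gamma(t_j)$. Together with $m_j\ge ce^{-L}$, this implies
\begin{equation}\label{density}
t_j^2\le CL,\qquad m_j\asymp e^{-t_j^2/2},\qquad \gamma(z)\asymp m_j\ \text{ for }|z-t_j|\le h .
\end{equation}

\section{Higher representations}\label{higher}

The following lemma is a variant of the estimates in \cite{EKLM}. As there, hypercontractivity is combined with the argument of \cite{gowers}.

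\begin{lemma}\label{mix}
Let $K$ be an integer with $5\le K\le n^{1/20}$. Suppose that $|f_j|\le1$ and $\|f_j\|_1\le\delta_j$, where $\delta_j\ge e^{-K}$. Then
\[
|\T_2(f_1,f_2,f_3)|\le CK^{13}n^{-1}\delta_1\delta_2\delta_3 .
\]
Moreover $\|\widehat f_1(\pi)\|_\op\le CK^5n^{-1}\delta_1$ for every higher $\pi$.
\end{lemma}

\begin{proof}
Let $r=\lfloor n/2\rfloor$. The highest weight of $\pi$ is an integer vector $\lambda$ with $\lambda_1\ge\dots\ge\lambda_{r-1}\ge|\lambda_r|$. Call $d=\sum|\lambda_i|$ its level. The higher representations are those of level $d\ge2$. The eigenvalue of $-\Delta$ on the matrix coefficients of $\pi$ is
\[
\sum_i\lambda_i(\lambda_i+n-2i)\le d(n+d-2).
\]

Let $l\le\min(d,r-2)$ have the same parity as $d$, and let $\nu=(1,\dots,1,0,\dots,0)$ have $l$ ones. The partial sums of $\lambda$ are at least those of $\nu$, and $\lambda-\nu$ is a sum of positive roots. For $n$ even, the last two simple roots require in addition that $\lambda_1+\dots+\lambda_{r-1}-l\pm\lambda_r$ be even and nonnegative. This follows from the two conditions on $l$. Hence $\nu$ and its Weyl conjugates are weights of $\pi$ \cite[\S21.3]{humphreys}. Therefore $d_\pi\ge2^l\binom rl\ge(2r/l)^l$. Taking $l=d$, or $l\in\{K-1,K\}$, we find that
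\begin{equation}\label{dims}
d_\pi\ge(n/2K)^d\quad\text{if }d\le K,\qquad d_\pi\ge n^2e^{6K}\quad\text{if }d>K .
\end{equation}

Let $F_j$ be the projection of $f_j$ onto level $d$, where $d\le K$. By H\"older's inequality and \eqref{hyper} with $p=K$,
\[
\|F_j\|_2^2\le\delta_j^{1-1/K}\|F_j\|_K\le e\,\delta_jK^{2d}\|F_j\|_2 .
\]
Thus $\|F_j\|_2\le e\,\delta_jK^{2d}$.

By \eqref{PW}, a family of representations of dimension at least $D$ contributes to $\T$ at most $D^{-1/2}$ times the product of the $L^2$ norms of the three projections. Hence
\[
|\T_2|\le e^3\delta_1\delta_2\delta_3\sum_{d=2}^K\big(K^6\sqrt{2K/n}\big)^d+n^{-1}e^{-3K}.
\]
This proves the first assertion. The second follows in the same way from \eqref{dims}, since $\|\widehat f_1(\pi)\|_\op$ is at most $d_\pi^{-1/2}$ times the $L^2$ norm of the projection of $f_1$ onto the level of $\pi$.
\end{proof}

We use the lemma with $K=\lceil C_0(L+\log n)\rceil$, where $C_0$ is a large absolute constant. Then $K\le Cn^{1/50}$. Replacing a set by its complement only changes the sign of its nontrivial Fourier coefficients. So when $f_j$ is $\one_{A_j}$ or $\one_{A_j^\star}$, we may take $\delta_j=Cm_j$.

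\section{Approximation by caps}\label{align}

Let $\eta=c_1L^{-8}$, where $c_1$ is a small absolute constant to be chosen in \S\ref{moderate}. The threshold $n_0$ is chosen after $c_1$. If $\T(\bA)\le\T(\bA^\star)-\eta n^{-1/2}M$, then \eqref{mainineq} follows from \eqref{HSbound} and $\Dist\le2$. We therefore assume that
\begin{equation}\label{near}
\T(\bA)>\T(\bA^\star)-\eta\,n^{-1/2}M .
\end{equation}

\begin{lemma}\label{alignlemma}
After a symmetry has been applied, the functions $f_j=\one_{A_j}-\one_{A_j^\star}$ have the following property. The first row of $N(f_j)$ is $(-r_j,0,\dots,0)$, where
\[
r_j=\int|z-t_j|\,|f_j|\le C\eta\,m_j .
\]
\end{lemma}

\begin{proof}
Put $P_j=N(\one_{A_j})/\big((1+Cn^{-1/4})m_j\big)$, so that $\|P_j\|_\HS\le1$ by \eqref{HSbound}. Let $P=P_1P_2P_3$. We have $\T_0(\bA)=\T_0(\bA^\star)$ and $\T_1(\bA^\star)=n^{-1/2}M$. By \eqref{T1}, \eqref{near} and Lemma~\ref{mix},
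\[
\tr P\ge1-\eta-Cn^{-1/4}-CK^{13}n^{-1/2}\ge1-2\eta .
\]
The last inequality uses $L\le n^{1/50}$.

Let $\lambda_1,\lambda_2,\dots$ be the eigenvalues of $P$, in order of decreasing modulus. The majorization inequalities of Weyl and Horn \cite[Chapters II--IV]{bhatia}, followed by H\"older's inequality, give
\[
\sum_i|\lambda_i|^{2/3}\le\prod_j\|P_j\|_\HS^{2/3}\le1 .
\]
Hence $1-2\eta\le\sum|\lambda_i|\le|\lambda_1|^{1/3}$. It follows that $|\lambda_1|\ge1-6\eta$ and $\sum_{i\ge2}|\lambda_i|\le4\eta$. Nonreal eigenvalues occur in conjugate pairs, so $\lambda_1$ is real. It is positive because the trace is close to $1$.

Choose a real unit vector $v_1$ with $v_1^TP=\lambda_1v_1^T$. Define unit vectors $v_2,v_3$ and positive numbers $\theta_j$ successively by
\[
v_j^TP_j=\theta_jv_{j+1}^T\qquad(j=1,2,3).
\]
The third of these equations is consistent because $v_1$ is an eigenvector. We have $\theta_j\le1$ and $\theta_1\theta_2\theta_3=\lambda_1$, so $\theta_j\ge1-6\eta$.

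Choose $u_j\in\SO(n)$ with $u_je_1=v_j$, and replace $A_j$ by $u_j^{-1}A_ju_{j+1}$. The first row of $P_j$ becomes $(\theta_j,0,\dots,0)$. The function $f_j$ has mean zero, and its sign is opposite to that of $z-t_j$. Therefore
\[
\int|z-t_j||f_j|=-\int zf_j=m_j-N(\one_{A_j})_{11}\le6\eta\,m_j . \qedhere
\]
\end{proof}

\section{Expansion about caps}\label{expansion}

We measure the size of the perturbation by
\[
q_j=m_j^{-1}\int\min(|z-t_j|,h)\,|f_j|,\qquad q=\max_jq_j\le C\eta .
\]
We may assume that $q>0$. For $0<w\le h$, \eqref{density} and Chebyshev's inequality give
\begin{equation}\label{layers}
\int_{|z-t_j|\le w}|f_j|\le Cm_jw,\qquad \int_{|z-t_j|>w}|f_j|\le m_jq/w .
\end{equation}
Since $c_1$ is small, we may take $w=\sqrt q$. This yields
\begin{equation}\label{size}
\|f_j\|_1\le Cm_j\sqrt q,\qquad\text{and hence}\qquad \Dist(\bA)^2\le CLq .
\end{equation}
It therefore suffices to prove that
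\begin{equation}\label{goal}
\T(\bA)\le\T(\bA^\star)-c\,n^{-1/2}Mq .
\end{equation}

Expand
\[
\T(\bA)-\T(\bA^\star)=\sum_{j=1}^3\mathcal L_j+\sum_{j=1}^3\mathcal B_j+\mathcal R,
\]
where
\[
\mathcal L_1=\T(f_1,\one_{A_2^\star},\one_{A_3^\star}),\qquad
\mathcal B_1=\T(f_1,f_2,\one_{A_3^\star}),\qquad
\mathcal R=\T(f_1,f_2,f_3),
\]
and the other terms are obtained by cyclic permutation. The conclusion of Lemma~\ref{alignlemma} is also invariant under cyclic permutation, so only these three terms need to be estimated.

\begin{lemma}\label{first}
$\mathcal L_j\le-c\,n^{-1/2}Mq_j$.
\end{lemma}

\begin{proof}
We have $\mathcal L_1=\int f_1(g)\,U(g_{11})\,d\mu(g)$. Here $U(s)$ is the measure of
\[
\{\xi\in S^{n-1}:\xi\cdot v>\tau_2,\ \xi\cdot v'>\tau_3\}
\]
for unit vectors with $v\cdot v'=s$.

The projection $y$ of $\xi$ to the plane spanned by $v,v'$ has density $\frac{n-2}{2\pi}(1-|y|^2)_+^{(n-4)/2}$. Rotate one of the two half-planes about the origin. A point of its boundary line moves in the normal direction with velocity equal to its coordinate along that line. Integrating this velocity along the ray that bounds the intersection gives
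\[
U'(s)=\frac{(1-Q)_+^{(n-2)/2}}{2\pi\sqrt{1-s^2}},\qquad
Q=\frac{\tau_2^2+\tau_3^2-2s\tau_2\tau_3}{1-s^2}.
\]
Here $Q$ is the squared norm of the point at which the two boundary lines meet.

In particular $U$ is nondecreasing. If $|\sqrt n\,s-t_1|\le h$, then $nQ=t_2^2+t_3^2+O(L^{3/2}n^{-1/2})$, so $U'(s)\ge c\,m_2m_3$ by \eqref{density}. Consequently
\[
\mathcal L_1=-\int|f_1|\,|U(g_{11})-U(\tau_1)|\le-c\,n^{-1/2}m_2m_3\int\min(|z-t_1|,h)|f_1| . \qedhere
\]
\end{proof}

To prove \eqref{goal}, it remains to bound $|\mathcal B_1|$ and $|\mathcal R|$ by a sufficiently small absolute multiple of $n^{-1/2}Mq$. There are two cases.

\section{Perturbations of moderate size}\label{moderate}

Suppose that $q\ge(M/n)^{20}$. If $C_0$ is large, the bounds $Cm_j\sqrt q$ in \eqref{size} exceed $e^{-K}$. By Lemma~\ref{mix}, the higher representations contribute at most
\[
CK^{13}n^{-1}Mq\le Cn^{-1/5}\cdot n^{-1/2}Mq
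\]
to $\mathcal B_1$ and to $\mathcal R$. The trivial representation contributes nothing, since $\int f_1=0$.

By Lemma~\ref{alignlemma}, the defining representation contributes to $\mathcal B_1$ exactly
\[
n^{-1/2}m_3\big(N(f_1)N(f_2)\big)_{11}=n^{-1/2}m_3r_1r_2 .
\]
By \eqref{layers}, the set on which $f_j\neq0$ and $|z-t_j|>h$ has measure at most $m_jq\sqrt L$. Applying Lemma~\ref{stein}(b) to this set, and using \eqref{density}, we obtain
\[
r_j\le CL\,m_jq\sqrt{\log(e/q)} .
\]
The same lemma and \eqref{size} give
\[
\|N(f_j)\|_\HS\le Cm_j\sqrt{qL\log(e/q)} .
\]
So by \eqref{T1}, the defining representation contributes to $\mathcal B_1$ and to $\mathcal R$ at most
\[
Cn^{-1/2}ML^2q^{5/4}\le Cc_1^{1/4}\,n^{-1/2}Mq .
\]
Choose $c_1$ sufficiently small, and then $n_0$ sufficiently large. Then \eqref{goal} follows from Lemma~\ref{first}.

\section{Very small perturbations}\label{tiny}

Suppose that $q<(M/n)^{20}$. Then
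\begin{equation}\label{negl}
n\,q^{11/10}\le Cn^{-1}Mq,
\end{equation}
so errors of size $O(nq^{11/10})$ are negligible.

Put $w=q^{2/5}\le h$, and let $f_j'$ be the restriction of $f_j$ to the layer $|z-t_j|\le w$. By \eqref{layers} and \eqref{size},
\[
\|f_j-f_j'\|_1\le Cq^{3/5},\qquad \|f_j\|_1\le Cq^{1/2}.
\]
The form $\T$ is bounded by the product of the $L^1$ norms of any two arguments and the $L^\infty$ norm of the third. Replacing $f_j$ by $f_j'$ in $\mathcal B_1$ and $\mathcal R$ therefore causes an error $O(q^{11/10})$.

Write the first row of $x\in\SO(n)$ as $(s,\sqrt{1-s^2}\,\omega)$, and the first column of $y\in\SO(n)$ as $(s',\sqrt{1-s'^2}\,\omega')$. When $x,y$ are independent and Haar distributed, the variables $s,s',\omega,\omega'$ are independent, and $\omega,\omega'$ are uniform on $S^{n-2}$. We have
\begin{equation}\label{cosine}
((xy)^{-1})_{11}=ss'+\sqrt{(1-s^2)(1-s'^2)}\ \omega\cdot\omega' .
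\end{equation}
The density of $\omega\cdot\omega'$ is at most $C\sqrt n$. Thus, given that $x$ and $y$ lie in their layers, the probability that $(xy)^{-1}$ lies in the third layer is $O(w)$. It follows that
\[
|\T(f_1',f_2',f_3')|\le Cw^3=Cq^{6/5}.
\]
This disposes of $\mathcal R$.

By \eqref{cosine}, $(xy)^{-1}\in A_3^\star$ if and only if $\omega\cdot\omega'>\beta(s,s')$, where
\[
\beta(s,s')=\frac{\tau_3-ss'}{\sqrt{(1-s^2)(1-s'^2)}} .
\]
On the layers, $\beta$ differs from $\beta_0=\beta(\tau_1,\tau_2)$ by $O(w/\sqrt n)$. Replacing $\beta$ by $\beta_0$ causes a further error $O(w^3)$. Therefore
\begin{equation}\label{boundary}
\mathcal B_1=\iint F(\omega)F'(\omega')\one_{\omega\cdot\omega'>\beta_0}\,d\omega\,d\omega'+O(q^{11/10}),
\end{equation}
where $F=\E[f_1'(x)\mid\omega]$ and $F'=\E[f_2'(y)\mid\omega']$.

We first bound these functions in $L^2$. For fixed $\omega$,
\[
F(\omega)=\int_{|z-t_1|\le w}\phi(z,\omega)\gamma(z)\,dz,\qquad \phi=\E[f_1\mid z,\omega],\qquad|\phi|\le1 .
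\]
On this interval $\gamma\le Cm_1$. A density bounded by $Cm_1$ and having total mass $b$ has first absolute moment at least $b^2/(4Cm_1)$ about any point. Hence
\[
F(\omega)^2\le Cm_1\int_{|z-t_1|\le w}|z-t_1|\,|\phi|\,\gamma\,dz .
\]
Integrate in $\omega$, and argue likewise for $F'$, to obtain
\begin{equation}\label{L2}
\|F\|_2\le Cm_1\sqrt q,\qquad \|F'\|_2\le Cm_2\sqrt q .
\end{equation}

The kernel in \eqref{boundary} acts on spherical harmonics of degree $\ell$ by a scalar $\sigma_\ell$, with $|\sigma_\ell|\le1$. Consider first $\ell=0$ and $\ell=1$. We know that $\int f_1=0$, and by Lemma~\ref{alignlemma} that $\int f_1\sqrt{1-s^2}\,\omega\,d\mu=0$. Passing from $f_1$ to $f_1'$ and replacing $s$ by $\tau_1$, we get
\[
\Big|\int F\,d\omega\Big|+\Big|\int F(\omega)\,\omega\,d\omega\Big|\le C(q^{3/5}+w^2)\le Cq^{3/5}.
\]
Since $\|F'\|_1\le Cq^{1/2}$, these two degrees contribute $O(nq^{11/10})$ to \eqref{boundary}.

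For $\ell\ge2$, $\sigma_\ell$ is a matrix entry of a Fourier coefficient of the cap $\{g_{11}>\beta_0\}\subset\SO(n-1)$, at a higher representation. Now $\sqrt{n-1}\,\beta_0=t_3+O(L/\sqrt n)$. Thus this cap or its complement has measure at most
\[
e^{-(n-1)\beta_0^2/2}\le Cm_3 .
\]
Lemma~\ref{mix} for $\SO(n-1)$ gives $|\sigma_\ell|\le CK^5m_3/n$. Combining this with \eqref{L2} and \eqref{negl}, we conclude that
\[
|\mathcal B_1|+|\mathcal R|\le CK^5n^{-1}Mq\le Cn^{-2/5}\cdot n^{-1/2}Mq .
\]
Thus \eqref{goal} holds in this case too, and Theorem~\ref{main} is proved. \qed

\section{Fourier coefficients of sets}\label{coeff}

Let $G$ and $m$ be as in Theorem~\ref{fourier}.

\begin{proposition}\label{convex}
Let $\pi$ be a nontrivial irreducible orthogonal representation of $G$ on a real space $V$. Let $u,v\in V$ be unit vectors, let $-1<t<1$, and put $\varphi(x)=(x-t)_+$. Then
\[
\int_G\varphi(\langle\pi(g)u,v\rangle)\,d\mu(g)\le\int_{S^m}\varphi(x_1)\,dx .
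\]
The inequality is strict unless $\dim V=m+1$.
\end{proposition}

\begin{proof}
The Laplacian of $S^m$ acts on functions of $x=x_1$ by
\[
D_m\psi=(1-x^2)\psi''-mx\psi' .
\]
Let $\psi_s=e^{sD_m}\varphi$. For $s>0$ this function is smooth on $[-1,1]$. It tends uniformly to $\varphi$ as $s\to0$, and to the constant $\int_{S^m}\varphi$ as $s\to\infty$. Since
\[
(D_m\psi)''=(D_{m+4}-2m-2)\psi''
\]
and $\varphi''$ is a positive measure, positivity of the heat kernel of $D_{m+4}$ gives $\psi_s''>0$ on $(-1,1)$.

Define
\[
\Phi(s)=\max_{|u|=|v|=1}\int_G\psi_s(f_{u,v})\,d\mu,\qquad f_{u,v}(g)=\langle\pi(g)u,v\rangle .
\]
We claim that the continuous function $\Phi$ is nondecreasing. The inequality then follows on comparing $s=0$ with $s=\infty$.

Fix $s>0$ and a maximizing pair $u,v$. Write $\psi=\psi_s$ and $f=f_{u,v}$. Criticality with respect to $u$ means that
\begin{equation}\label{crit}
\int\psi'(f)\,\pi(g)^{-1}v\,d\mu=\lambda u,\qquad\text{where }\lambda=\int f\psi'(f)\,d\mu .
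\end{equation}
We have $\lambda>0$, because $f$ is nonconstant with mean zero and $\psi'$ is strictly increasing.

The orbit of $u$ has dimension $m'\ge m$. Choose $X_1,\dots,X_{m'}$ in the Lie algebra so that the vectors $\pi(X_i)u$ are orthonormal. They are orthogonal to $u$. Regarding the $X_i$ as left invariant vector fields, we have $X_if=\langle\pi(g)\pi(X_i)u,v\rangle$. By Bessel's inequality,
\begin{equation}\label{bessel}
f^2+\sum_i(X_if)^2\le1 .
\end{equation}
Integration by parts and \eqref{crit} give
\[
\int\psi''(f)\sum_i(X_if)^2=-\sum_i\int\psi'(f)X_i^2f=-\lambda\sum_i\langle\pi(X_i)^2u,u\rangle=m'\lambda .
\]
Therefore
\[
\int(D_m\psi)(f)\,d\mu=\int\psi''(f)\Big(1-f^2-\sum_i(X_if)^2\Big)d\mu+(m'-m)\lambda\ge0 .
\]
The left side is a lower bound for the lower right derivative of $\Phi$ at $s$. This proves the claim.

If equality holds in the proposition, then $\Phi$ is constant. For a maximizing pair at any $s>0$, it follows that $m'=m$ and that \eqref{bessel} is an identity. By Schur's lemma, each of the $m+1$ terms on its left side has mean $1/\dim V$. Hence $\dim V=m+1$.
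\end{proof}

\begin{proof}[Proof of Theorem~\ref{fourier}]
Let $a=\mu(E)\in(0,1)$, and choose $t$ so that $\{x_1>t\}\subset S^m$ has measure $a$. In the setting of Proposition~\ref{convex},
\begin{equation}\label{top}
\int_Ef_{u,v}\,d\mu\le at+\int_G(f_{u,v}-t)_+\,d\mu\le at+\int_{S^m}(x_1-t)_+\,dx=\Psi_m(a).
\end{equation}
This bounds the operator norm of $\widehat{\one_E}(\pi)$ for real irreducible $\pi$. A nontrivial irreducible unitary representation, regarded as a real one, is an orthogonal sum of such representations, so the same bound holds for it. The second assertion follows from \eqref{PW} and the Cauchy-Schwarz inequality.
\end{proof}

\section{Convolutions of many sets}\label{manysec}

We prove Theorem~\ref{many}. Constants now depend on $n$ and $\eps$, but not on $k$. Put
\[
\rho_j=\Psi_{n-1}(a_j),\qquad R=\prod_j\rho_j,\qquad P_j=\rho_j^{-1}\int_{A_j}g\,d\mu(g).
\]
By Theorem~\ref{fourier}, $\|P_j\|_\op\le1$. The density of $g_{11}$ is bounded, so $f_j=\one_{A_j}-\one_{A_j^\star}$ satisfies
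\begin{equation}\label{qj}
\|f_j\|_1^2\le Cq_j,\qquad\text{where now }\ q_j=1-(P_j)_{11}=\rho_j^{-1}\int|g_{11}-\tau_j||f_j| .
\end{equation}

\begin{lemma}\label{gap}
There is $\theta<1$, depending only on $n$ and $\eps$, with the following properties.
\begin{enumerate}
\item[(a)] $\|\widehat{\one_{A_j}}(\pi)\|_\op\le\theta\rho_j$ for every higher $\pi$.
\item[(b)] The product of the two largest singular values of $P_j$ is at most $\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The bound $d_\pi^{-1/2}$ from \eqref{PW} disposes of all but finitely many $\pi$. The defining representation is the only irreducible real representation of $\SO(n)$ of dimension $n$. So for each remaining $\pi$, the second inequality in \eqref{top} is strict. It is uniformly strict by compactness in $(a,u,v)$.

(b) Apply a symmetry so that the largest singular value is $(P_j)_{11}=1-q_j$. By \eqref{qj}, $\|P_j-E_{11}\|_\op\le C\sqrt{q_j}$. The product in question is therefore at most $\min\big((1-q_j)^2,C\sqrt{q_j}\big)$, which is bounded away from $1$.
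\end{proof}

In $\T_2$, estimate two factors by the Cauchy-Schwarz inequality and \eqref{PW}, and the rest by Lemma~\ref{gap}(a). This gives $|\T_2(\bA)|\le C\theta^kR$, and likewise for $\bA^\star$. Moreover $\T_1(\bA)=nR\tr P$, where $P=P_1\cdots P_k$, and $\T_1(\bA^\star)=nR$.

Let $\eta$ be a small constant, and let $k$ be large in terms of $\eta$. We may assume that $\T(\bA)\ge\T(\bA^\star)-\eta R$, since otherwise there is nothing to prove. Then $\tr P\ge1-\eta$.

Apply Lemma~\ref{gap}(b) to the second exterior power of $P$. The two eigenvalues of largest modulus satisfy $|\lambda_1\lambda_2|\le\theta^k$, so $|\lambda_2|\le\theta^{k/2}$. Hence $\lambda_1$ is real and at least $1-2\eta$. As in the proof of Lemma~\ref{alignlemma}, a left eigenvector determines a symmetry after which the first row of each $P_j$ is $(1-q_j,0,\dots,0)$, and $\prod(1-q_j)=\lambda_1$. In particular
\[
Q=\sum_jq_j\le C\eta .
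\]

The matrices $P_j$ are now block triangular. By \eqref{qj}, their lower right blocks have norms at most $C\sqrt{q_j}$, which is less than $\frac12$ if $\eta$ is small. Therefore
\begin{equation}\label{std}
\tr P\le\prod_j(1-q_j)+C2^{-k}Q\le1-\tfrac12Q+C2^{-k}Q .
\end{equation}

Telescoping twice writes $\T_2(\bA)-\T_2(\bA^\star)$ as a sum of two kinds of terms.

For each pair $i<j$ there is a term with arguments $f_i$ and $f_j$, in which each other argument is $\one_{A_l}$ or $\one_{A_l^\star}$. Since $\|\widehat f(\pi)\|_\op\le\|f\|_1$, this term is at most $C\theta^kR\|f_i\|_1\|f_j\|_1$. By \eqref{qj}, these terms sum to at most $Ck\theta^kRQ$.

For each $j$ there is a term with argument $f_j$, in which all other arguments are caps. It equals $\int f_j(g)\,U_j(g_{11})\,d\mu$, where
\[
U_j=\sum_{\ell\ge2}d_\ell\Big(\prod_{i\ne j}b_{i,\ell}\Big)Z_\ell,\qquad b_{i,\ell}=\int_{A_i^\star}Z_\ell(g_{11})\,d\mu .
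\]
Here $Z_\ell$ is the zonal polynomial of degree $\ell$ on $S^{n-1}$ with $Z_\ell(1)=1$, and $d_\ell\ge\ell$ is the dimension of the space of spherical harmonics of degree $\ell$. We have $|b_{i,\ell}|\le\min(\theta\rho_i,d_\ell^{-1/2})$, and $|Z_\ell'|\le\ell^2$ by Markov's inequality. Use the bound $d_\ell^{-1/2}$ for ten of the factors and the bound $\theta\rho_i$ for the others. This gives $|U_j'|\le C\theta^kR$. Since $f_j$ has mean zero,
\[
\Big|\int f_jU_j\Big|=\Big|\int f_j\,(U_j-U_j(\tau_j))\Big|\le C\theta^kRq_j .
\]

Combining these bounds with \eqref{std}, we obtain
\[
\T(\bA)-\T(\bA^\star)\le\big(-\tfrac n2+C2^{-k}+Ck\theta^k\big)RQ\le-RQ
\]
for large $k$. By \eqref{qj}, $\Dist(\bA)^2\le CQ$. This proves Theorem~\ref{many}. \qed

\end{document}
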